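\documentclass[preprint,aps]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tr}{\operatorname{tr}}
\begin{document}
\title{Counting the Smooth Orientations of the Ground-State Interface in a Random Medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The roughness of the ground-state interface of the random bond Ising model is bounded rigorously, for the single-valued $d$-dimensional lattice interface used in minimum-cut simulations. The width is related to the determinant of a stiffness matrix, which obeys a sum rule over orientations. It is proved that in $d=2$ the slopes at which an $L\times L$ interface has width at most $w$ are covered by $Cw^6$ discs of radius $Cw/L$, a number that does not grow with $L$. The roughness exponent $\zeta$ is therefore positive outside a set of slopes of Hausdorff dimension zero. For $d\le3$ and $z<(4-d)/5$, the slopes with $\zeta\le z$ have codimension at least $(4-d-5z)/(1+dz)$. A $[11\ldots1]$ interface pinned at one point is shown to reach heights of order at least $L^{d/(2d+1)}$. Nothing is assumed about the surface tension or the existence of exponents. The bounds are compared with numerical and analytical estimates.
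\end{abstract}
\maketitle

A domain wall in a disordered crystal is subject to two competing effects. Impurities reward it for wandering, while the lattice can lock it to a flat plane. Which effect wins may depend on the orientation of the wall. The same competition arises for cracks and for the bottlenecks of random flow networks. Continuum theories avoid the issue by assuming a finite stiffness from the outset. On a lattice the stiffness is generated by the model itself, and it may be infinite in some directions.

The question studied here is how many orientations of a $d$-dimensional lattice interface can be smooth at zero temperature. I consider the model for which Middleton \cite{middleton} computed exact ground states, with arbitrary slope. The aim is a bound that holds for every sample size $L$ and limits the set of slopes at which the width $W$ is small.

The approach is to solve for all parallel interfaces at once, each held in a weak parabolic well. In the resulting quadratic program, one family of clusters determines both the stiffness and the response to the disorder. A small width then forces the determinant of the stiffness to be large, while convexity bounds the integral of this determinant over slopes. In $d=2$ it follows that, of the roughly $(L/w)^2$ orientations that can be told apart at height resolution $w$, at most $Cw^6$ have $W\le w$. The precise statements are Theorems 1 and 2 below. Theorem 3 treats the pinned geometry of the simulations.

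Write the sites as $v=(x,y)\in\Z^d\times\Z$. Each bond $e$ is directed from a site $v$ to $v'=v+e_i$, $1\le i\le d+1$, with $e_{d+1}$ vertical. The couplings $J_e$ are independent and uniform on $[0,1)$. An interface is a function $h:\Z^d\to\Z$ that is non-increasing in each coordinate, and the up spins fill $S=\{y\le h(x)\}$. This is the restriction imposed in Ref.~\cite{middleton} by making backward bonds too costly to cut. Let $\Lambda=\{1,\ldots,L\}^d$, fix a slope $p\in(0,\infty)^d$, and put $a(v)=y+p\cdot x$. An interface is admissible at level $t$ if $h(x)=\lfloor t-p\cdot x\rfloor$ outside $\Lambda$. Its energy, half of the Ising excess energy, is
\begin{equation}\label{energy}
{\cal H}(h)=\sum_{e=(v,v')}J_e\,[1_S(v)-1_S(v')],
\end{equation}
where the sum is over bonds touching the cylinder $\Lambda\times\Z$. There are finitely many admissible interfaces, and the minimizer $h_t$ is almost surely unique. The width and the roughness exponent are defined by
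\begin{equation}
W(L,p)^2=L^{-d}\sum_{x\in\Lambda}\E\,[h_0(x)+p\cdot x]^2,\qquad
\zeta(p)=\liminf_{L=2^n\to\infty}\frac{\ln[1+W(L,p)]}{\ln L}.
\end{equation}
The $[11\ldots1]$ orientation is $p=(1,\ldots,1)$. Throughout, $1\le d\le3$, $R\ge1$ is fixed, $Q=[1/R,R]^d$, and $U=[1/(2R),2R]^d$. Constants $c,C$ depend only on $d$ and $R$.

For $d=1$ the accepted exponent is $\zeta=2/3$ \cite{huse}. Middleton found $\zeta=0.41\pm0.01$ and $0.22\pm0.01$ in $d=2,3$, and further orientations were simulated by Alava and Duxbury \cite{alava}. The analytical estimates $0.208(4-d)$ \cite{fisher} and $2(4-d)/9$ \cite{hh} have since been followed by a three-loop expansion \cite{threeloop}. The closest rigorous work is that of Dembin, Elboim, Hadas and Peled \cite{dehp}. They proved $(4-d)/5\le\zeta\le(4-d)/4$ for real-valued heights with quadratic elasticity. Their proof uses an exact invariance under shears, the statistical tilt symmetry \cite{schulz}, which Eq.~(\ref{energy}) lacks.

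For lattice models, Bovier and K\"ulske \cite{bk} excluded translation-covariant interface states for solid-on-solid surfaces in $d=2$. Bassan, Gilboa and Peled \cite{bgp} showed that the axis interface of the Ising ferromagnet is flat for $d\ge3$ and weak disorder. Dembin and Garban \cite{dg} gained a logarithm in the variance bound for the minimum cut. I know of no published power-law lower bound on the width of the lattice interface for $d\ge2$.

Several tools below are borrowed. The link between nested minimum cuts and quadratic programs is standard \cite{ggt}, and parabolic wells were combined with minimum cuts in Ref.~\cite{mlw}. The formula for the response to the disorder is known in isotonic regression \cite{mw}. Lower bounds from the part of an observable linear in the disorder go back to Wehr and Aizenman \cite{wa}. The role of curvature in roughness bounds is familiar from first-passage percolation \cite{np}, and the Monge--Amp\`ere measure has been used in stochastic homogenization \cite{as}. The main new step is the inequality (\ref{key}), in which only the determinant of the stiffness appears.

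The construction starts by stacking the ground states. Make the couplings periodic in $y$ with a large period $M$. An interface at level $t$ cuts only bonds with $|a-t|\le CL$, so for $M\ge C'L$ this does not change the law of any $h_t$. No constant will depend on $M$. Let $V$ be one period of the cylinder, and set $\langle f,f'\rangle=|V|^{-1}\sum_V\bar ff'$ and $\|f\|^2=\langle f,f\rangle$. Functions on $V$ are extended periodically in $y$ and by zero outside the cylinder. Write $\nabla_e\psi=\psi(v')-\psi(v)$.

Let $K_p$ be the set of real $\psi$ for which $u=a+\psi$ is non-decreasing along every bond. Equivalently, $\nabla_e\psi\ge-p_i$ for bonds in direction $i$, with $p_{d+1}=1$. Each set $\{u\le t\}$ is then an admissible interface at level $t$. A bond $e$ is cut for a set of levels of length $\nabla_eu$, so
\begin{equation}\label{coarea}
\int_0^M{\cal H}(\{u\le t\})\,dt=\sum_eJ_e\nabla_eu=\sum_eJ_e\nabla_ea+|V|\,\langle g,\psi\rangle .
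\end{equation}
The sums run over one period, and $g(v)$ is the sum of the couplings entering $v$ minus the sum of those leaving it.

Since Eq.~(\ref{energy}) is linear in $1_S$, we have ${\cal H}(h\vee h')+{\cal H}(h\wedge h')={\cal H}(h)+{\cal H}(h')$. With uniqueness, this gives $h_t\le h_{t'}$ for $t\le t'$. Define $u^0(v)=\inf\{t:y\le h_t(x)\}$. Its sublevel sets are the ground states for almost every $t$. By Eq.~(\ref{coarea}), $\psi^0=u^0-a$ therefore minimizes $\langle g,\psi\rangle$ on $K_p$.

The size of $\psi^0$ is controlled by $W$. The square $\psi^0(v)^2$ is the integral of $2|a(v)-t|$ over those $t$ for which $v$ lies between the interface $h_t$ and the plane $a=t$. Put $D_t(x)=h_t(x)+p\cdot x-t$. Column $x$ contains at most $|D_t(x)|+1$ such sites, each with $|a-t|\le|D_t(x)|$. For $0\le t\le1$ we have $D_0-1\le D_t\le D_1+1$, and integer shifts of $t$ preserve the law of $D_t$. Hence $\E\|\psi^0\|^2\le C(1+W^2)$.

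Now add a well of strength $0<\mu\le1$, and let $\psi_p$ be the unique minimizer in
\begin{equation}\label{qp}
\Phi(p)=\min_{\psi\in K_p}\left\{\langle g,\psi\rangle+\frac\mu2\|\psi\|^2\right\}.
\end{equation}
Thus $\psi_p$ is the orthogonal projection of $-g/\mu$ on $K_p$. Because $\psi^0$ minimizes the first term, $\|\psi_p\|\le\|\psi^0\|$, and so
\begin{equation}\label{narrow}
\E\|\psi_p\|^2\le C\,[1+W(L,p)^2].
\end{equation}

The constraints are jointly linear in $(p,\psi)$, so $\Phi$ is convex in $p$. It is also Lipschitz. For $\psi\in K_p$ we have $|\nabla_e\psi|\le\nabla_e\psi+2p_i$, and the gradients in each direction sum to zero. Hence $|\langle g,\psi\rangle|=|V|^{-1}|\sum_eJ_e\nabla_e\psi|\le C$. Given $p,p'$ in a fixed compact neighborhood of $U$ in $(0,\infty)^d$, let $\lambda=\min\{1,\min_ip_i'/p_i\}$. Then $1-\lambda\le C|p-p'|$ and $\lambda\psi_p\in K_{p'}$. The value of $\lambda\psi_p$ in Eq.~(\ref{qp}) is at most $\Phi(p)+C|p-p'|$. Exchanging $p$ and $p'$ gives $|\Phi(p)-\Phi(p')|\le C|p-p'|$. Strong convexity then gives $\mu\|\psi_{p'}-\lambda\psi_p\|^2\le C|p-p'|$, so that
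\begin{equation}\label{stable}
\|\psi_{p'}\|^2\le2\|\psi_p\|^2+C|p-p'|/\mu .
\end{equation}

The derivatives of the solution can be read off from its clusters. Call a bond touching the cylinder tight if $\nabla_eu=0$, where $u=a+\psi_p$. A cluster is a connected component of the graph of tight bonds, and may be a single site. It is \emph{anchored} if it contains a site outside the cylinder, and \emph{free} otherwise. Since $u$ is constant on a cluster and increases by $M$ over a period, no cluster wraps around $V$.

The minimizer is the projection of $-g/\mu$ on the affine space where its tight constraints hold with equality. It therefore agrees, at each $(p,g)$, with one of finitely many affine functions of $(p,g)$. It is also continuous, by the estimates above and the contraction property of projections. Hence it is locally affine off a finite union of hyperplanes. The linear map $J\mapsto g$ is onto $\mathbb R^V$, so $g$ has a density. For almost every $p$, the point $(p,g)$ thus avoids these hyperplanes almost surely.

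Near such a point the tight bonds do not change, because a nonnegative affine function that vanishes at an interior point vanishes identically. A free cluster can be shifted slightly in either direction, so $u$ on it equals the cluster average of $a-g/\mu$. On an anchored cluster, $u$ equals the value of $a$ at an outside site. Let $x_*(v)$ be the mean of $x$ over the cluster of $v$ in the first case, and the $x$ coordinate of that outside site in the second. Let $P$ be the orthogonal projection on functions that are constant on free clusters and zero on anchored ones. Then
\begin{equation}\label{response}
\frac{\partial\psi_p}{\partial g}=-\frac P\mu,\qquad \frac{\partial\psi_p(v)}{\partial p}=x_*(v)-x .
\end{equation}
Inserting this in Eq.~(\ref{qp}) gives the stiffness matrix
\begin{equation}\label{stiff}
A(p)\equiv\mu I+\E\,\frac{\partial^2\Phi}{\partial p^2}
=\mu I+\frac{\mu}{|V|}\,\E\sum_{v\in V}(x-x_*)(x-x_*)^{T}.
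\end{equation}
The stiffness is thus $\mu$ times the mean gyration tensor of the clusters, up to the added term $\mu I$. This identity takes the place of tilt symmetry.

Convexity imposes three sum rules on $A$. For any ball $B\subset U$ of radius $\delta$,
\begin{equation}\label{sumrules}
\int_U\det A\,dp\le C,\qquad\int_U\tr A\,dp\le C,\qquad\int_B\tr A\,dp\le C\delta^{d-1}.
\end{equation}
To see this, note that $F=\E\Phi+\mu|p|^2/2$ is strictly convex with bounded gradient. Its distributional Hessian dominates $A\,dp$, since the singular part of the Hessian of each $\Phi$ is nonnegative. Mollify $F$. The gradient of the mollified function is injective with bounded range, so the integral of its Hessian determinant is bounded. The integral of its Laplacian is a boundary flux. Equation (\ref{sumrules}) follows from Fatou's lemma as the mollification is removed.

The response to the disorder will be measured through an integration by parts \cite{stein}. For uniform couplings, the boundary terms at $J=0,1$ must be removed. This can be done by rerouting. Let $G(J)$ be a Lipschitz function of finitely many couplings that is unchanged when a circulation around a plaquette is added to $J$. Any Lipschitz function of $g$ has this property. I claim that for each vertical bond $e$ there is a random variable $Y_e$, not depending on the choice of $G$, with
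\begin{equation}\label{ibp}
\E\,\frac{\partial G}{\partial J_e}=\E\,[G\,Y_e],\qquad
\E\Big|\sum_ec_eY_e\Big|^2\le C\sum_e|c_e|^2
\end{equation}
for all complex coefficients $c_e$.

Take three bond-disjoint paths joining the ends of $e$: the bond itself, and the detours around the two adjacent plaquettes in the directions $\pm e_1$. Let $n_j$, $j=1,2,3$, be the unit flows along them, regarded as vectors in the space of couplings. They differ by circulations, so $n_j\cdot\nabla_JG=\partial G/\partial J_e$ for each $j$. Let $\beta_j$ be the smallest distance to $\{0,1\}$ of a coupling on path $j$. Put $\beta=\beta_1+\beta_2+\beta_3$ and $\alpha_j=\beta_j/\beta$. Then $\partial G/\partial J_e=\sum_j\alpha_j\,n_j\cdot\nabla_JG$.

For almost all values of the other couplings, $\alpha_j$ is Lipschitz in the couplings on path $j$ and vanishes when one of them reaches $0$ or $1$. Integration by parts thus leaves no boundary term, and gives the first formula in Eq.~(\ref{ibp}) with $Y_e=-\sum_jn_j\cdot\nabla_J\alpha_j$. We have $|Y_e|\le3/\beta$ and $\Pr(\beta\le s)\le(2s)(6s)^2$, so $\E Y_e^2\le C$. Taking $G=1$ shows that $\E Y_e=0$. Each $Y_e$ depends on only seven couplings, so it is independent of all but a bounded number of the others. This proves the second formula.

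These ingredients give the central inequality. \emph{There are constants $c_0,c>0$ such that, for almost every $p\in U$, every $w\ge1$, and $M\ge C(L+w)$,}
\begin{equation}\label{key}
\E\|\psi_p\|^2\le w^2\ \text{ and }\ \tr A\le c_0\mu L^2
\quad\Longrightarrow\quad \det A\ge c\,\mu^{d-4}w^{-10}.
\end{equation}

To prove it, consider the plane wave $f(v)=\exp[i\omega a(v)+ik\cdot x]$, with $\omega\in(2\pi/M)\Z$ and $k\in[-\pi,\pi]^d$. Since $a=u-\psi_p$ and $u$ is constant on clusters, $f$ differs on each free cluster from a constant by at most $|\omega\psi_p(v)|+|k\cdot(x-x_*)|$. Let $q$ be the expected fraction of $V$ in anchored clusters. By Eq.~(\ref{stiff}),
\begin{equation}\label{wave}
\E\|f-Pf\|^2\le q+2\omega^2w^2+2\,k\cdot Ak/\mu .
\end{equation}
At most $1/8$ of the columns lie within distance $L/(16d)$ of the outside. An anchored site in any other column has $|x-x_*|\ge L/(16d)$. Hence $q\le1/8+(16d)^2\tr A/(\mu L^2)$, which is at most $1/4$ if $c_0$ is small enough. Restrict the wave vector to
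\begin{equation}\label{window}
|\omega|\le1/(4w),\qquad k\cdot Ak\le\mu/16 .
\end{equation}
Then the right side of Eq.~(\ref{wave}) is at most $1/2$, so $\E\|Pf\|^2\ge1/2$.

Let $e(v)$ be the vertical bond leaving $v$, and put $Z=\sum_{v\in V}f(v)Y_{e(v)}$. Changing each $J_{e(v)}$ at the rate $f(v)$ changes $g$ at the rate $(e^{-i\omega}-1)f$. Equations (\ref{response}) and (\ref{ibp}), applied to $G=\langle f,\psi_p\rangle$, give
\begin{equation}
\E\,[\langle f,\psi_p\rangle Z]=\mu^{-1}(1-e^{-i\omega})\,\E\|Pf\|^2,\qquad \E|Z|^2\le C|V| .
\end{equation}
By the Cauchy--Schwarz inequality, $|V|\,\E|\langle f,\psi_p\rangle|^2\ge c\,\omega^2/\mu^2$ throughout the region (\ref{window}). The ellipsoid in Eq.~(\ref{window}) lies inside $[-\pi,\pi]^d$ because $A\ge\mu I$. Its volume is $c\mu^{d/2}(\det A)^{-1/2}$. Parseval's identity, with $\omega$ summed over one period, now yields
\begin{equation}
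w^2\ge\E\|\psi_p\|^2=\frac1M\sum_\omega\int\frac{d^dk}{(2\pi)^d}\,|V|\,\E|\langle f,\psi_p\rangle|^2
\ge\frac{c\,\mu^{d/2}}{\mu^2w^3\sqrt{\det A}} .
\end{equation}
This is Eq.~(\ref{key}).

The smooth orientations can now be counted.

\medskip\noindent\textbf{Theorem 1.}
\emph{Let $L,w\ge1$ and $0<\delta\le1/(2R)$. The set $\{p\in Q:W(L,p)\le w\}$ is covered by $N$ balls of radius $2\delta$, where}
\begin{equation}\label{count}
N\le C\delta^{-d}\left[\delta^{4-d}w^{2d+2}+\frac{w^2}{\delta L^2}\right].
\end{equation}
\emph{There is a constant $C_1$ such that the second term may be omitted when $\delta\ge C_1w/L$. In particular, the set is covered by at most $CL^{2d-4}w^6$ balls of radius $Cw/L$. For $d=2$ this number is $Cw^6$, independently of $L$.}
\medskip

For the proof, take $\mu=\delta/w^2$ and $M$ sufficiently large. Choose a maximal family of points of the set at mutual distances greater than $2\delta$. The balls of radius $2\delta$ about these points cover the set. The balls of radius $\delta$ are disjoint and lie in $U$. On each of the smaller balls, Eqs.~(\ref{narrow}) and (\ref{stable}) give $\E\|\psi_p\|^2\le Cw^2$.

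Suppose first that $\tr A\le c_0\mu L^2$ on at least half of such a ball. By Eq.~(\ref{key}), the ball contributes at least $c\delta^d\mu^{d-4}w^{-10}$ to the first integral in Eq.~(\ref{sumrules}). The number of these balls is therefore at most $C\delta^{-d}\mu^{4-d}w^{10}$, which is the first term of Eq.~(\ref{count}). Each remaining ball contributes at least $c\delta^d\mu L^2$ to the second integral, and this gives the second term. By the third sum rule, a ball of this kind can exist only if $\delta\mu L^2\le C$, that is, only if $\delta\le Cw/L$. The last assertions follow by taking $\delta=C_1w/L$. If this value exceeds $1/(2R)$, they hold trivially, since a bounded number of such balls covers $Q$. This completes the proof.

\medskip\noindent\textbf{Theorem 2.}
\emph{For $0\le z<(4-d)/5$, the set $\{p\in(0,\infty)^d:\zeta(p)\le z\}$ has Hausdorff dimension at most}
\begin{equation}\label{dim}
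d-\frac{4-d-5z}{1+dz},
\end{equation}
\emph{and it is empty if this number is negative. For $d=2$ the dimension is at most}
\begin{equation}\label{dim2}
\min\left\{\frac{6z}{1-z},\ \frac{9z}{1+2z}\right\}.
\end{equation}
\emph{In particular, in $d=2$ the slopes with $\zeta(p)=0$ form a set of dimension zero.}
\medskip

To prove this, fix $z<z'<(4-d)/5$ and put $w=L^{z'}$. A slope with $\zeta\le z$ has $W\le w$ for infinitely many $L=2^n$. The two terms in Eq.~(\ref{count}) are equal when $\delta=(w^dL)^{-2/(5-d)}$. For this choice,
\begin{equation}
N\le C\delta^{-(d-\kappa)},\qquad \kappa=\frac{4-d-5z'}{1+dz'} .
\end{equation}
Thus $N\delta^s$ is summable over $n$ for every $s>d-\kappa$. If $\kappa>d$, then $N=0$ for large $n$. Otherwise, the covers with $n\ge n_0$ have total $s$-dimensional content tending to zero as $n_0\to\infty$. Letting $z'\downarrow z$ and $R\to\infty$ gives Eq.~(\ref{dim}), which equals $9z/(1+2z)$ for $d=2$. The same argument with $Cw^6$ discs of radius $Cw/L$ gives the other entry of Eq.~(\ref{dim2}).

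These bounds reach sets of orientations that have zero measure. In $d=2$ the dimension (\ref{dim2}) is below one for $z<1/7$. Hence $\zeta\ge1/7$ at almost every point of \emph{every} rectifiable curve of slopes, such as the mirror line $p_1=p_2$ through the $[111]$ direction. Theorem 1 also applies arbitrarily close to any given orientation. In a disc of radius $b/L$ contained in $Q$, the fraction of slopes with $W\le w$ is at most $Cw^8/b^2$. Misaligning the boundary of a $[111]$ sample by up to $L^\gamma$ lattice spacings, for any $0<\gamma<1$, therefore gives $W>L^{z}$ for each $z<\gamma/4$, apart from a vanishing fraction of misalignments.

In $d=3$ the dimension (\ref{dim}) is $(2+14z)/(1+3z)$, out of a possible three. In each dimension the bound first reaches $d$ at the Flory value $z=(4-d)/5$. The slopes with a smaller exponent thus have measure zero. The values $2/5$ and $1/5$ lie just below the measured $0.41\pm0.01$ and $0.22\pm0.01$ \cite{middleton}, and below both analytical estimates \cite{fisher,hh}.

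The integration by parts (\ref{ibp}) also gives a result for the $[11\ldots1]$ direction itself, when the interface is pinned at one point as in Ref.~\cite{middleton}. Use the height $\ell=y+x_1+\cdots+x_d$, and take the lattice periodic in $x\in(\Z/L\Z)^d$ at fixed $\ell$, with $L\ge3$. The bonds lead from $(x,\ell)$ to $(x,\ell+1)$ and to $(x+e_i,\ell+1)$. An interface is now a periodic integer function with $\eta(x+e_i)\le\eta(x)+1$. Let $\eta^*$ be the ground state subject to $\eta(0)=0$, with no limit on the height of the sample.

\medskip\noindent\textbf{Theorem 3.}
\emph{For every integer $r\ge1$,}
\begin{equation}\label{pin}
\Pr\Big(\max_x|\eta^*(x)|\le r\Big)\le C\left(r^{2d+1}/L^d\right)^{1/(2d+4)} .
\end{equation}
\medskip

Let $X_j$ be the lowest energy of an unpinned interface confined to the slab $|\eta-j(2r+1)|\le r$. Different slabs use disjoint sets of bonds, so $X_0,X_1,\ldots$ are independent and identically distributed. Each interface has zero net flux in a plaquette circulation, so Eq.~(\ref{ibp}) applies to Lipschitz functions of $X_0$. Each interface also cuts one vertical bond per column. The derivatives $\partial X_0/\partial J_e$ therefore sum to $L^d$ over the $(2r+1)L^d$ vertical bonds of the slab. Take $G=\varphi(X_0)$, where $\varphi'$ is the indicator of an interval $T$ of length $s$ and $|\varphi|\le s$. Then
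\begin{equation}\label{anti}
L^d\Pr(X_0\in T)=\E\Big[\varphi(X_0)\sum_eY_e\Big]\le Cs\,(rL^d)^{1/2}.
\end{equation}

An interface $\eta$ in slab $j\ge1$ can be pinned cheaply. The function $\rho(x)=x_1+\cdots+x_d$, with $0\le x_i<L$, is an interface, and so is $\eta\wedge\rho$. The latter vanishes at $x=0$. The only new bonds that it cuts are bonds cut by $\rho$ whose heads have height at most $b=j(2r+1)+r$. There are at most $b^d$ of these in each of the $d+1$ directions. Hence ${\cal H}(\eta^*)\le X_j+s$ for all $1\le j\le n$, with $s=C(nr)^d$.

If $\max|\eta^*|\le r$, then also $X_0\le{\cal H}(\eta^*)$. In that case either $X_0$ is the smallest of $X_0,\ldots,X_n$, or some other $X_j$ lies within $s$ of it. By independence and Eq.~(\ref{anti}), the probability is at most
\begin{equation}
\frac1{n+1}+Cn^{d+1}\epsilon,\qquad \epsilon=\left(r^{2d+1}/L^d\right)^{1/2}.
\end{equation}
For $\epsilon\le1$, the choice $n=\lceil\epsilon^{-1/(d+2)}\rceil$ gives Eq.~(\ref{pin}). For $\epsilon>1$ the bound is trivial.

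The pinned interface thus reaches heights of order at least $L^{2/5}$ in $d=2$ and $L^{3/7}$ in $d=3$. The second exponent is about twice the measured $\zeta$. A sample of height $H\ll L^{3/7}$ still constrains the pinned ground state with high probability, even when $H/L^{0.22}$ is large. This may bear on the slow crossovers seen in the scaling plots of Ref.~\cite{middleton}. Theorem 3 concerns the extreme height relative to the pin, however, and does not bound the rms width.

The results above are lower bounds, and they do not determine $\zeta$. Theorems 1 and 2 concern fixed boundaries, with the width measured from the boundary plane. They limit the size of the exceptional set of slopes without locating it, so I have not proved that $\zeta>0$ exactly in the $[11\ldots1]$ direction. The argument also uses single-valuedness, through which the disorder enters only by its divergence $g$. Interfaces with overhangs are not covered.

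\begin{thebibliography}{99}
\bibitem{middleton} A. A. Middleton, Phys. Rev. E {\bf 52}, R3337 (1995).
\bibitem{huse} D. A. Huse and C. L. Henley, Phys. Rev. Lett. {\bf 54}, 2708 (1985); D. A. Huse, C. L. Henley, and D. S. Fisher, {\it ibid.} {\bf 55}, 2924 (1985).
\bibitem{alava} M. J. Alava and P. M. Duxbury, Phys. Rev. B {\bf 54}, 14990 (1996).
\bibitem{fisher} D. S. Fisher, Phys. Rev. Lett. {\bf 56}, 1964 (1986).
\bibitem{hh} T. Halpin-Healy, Phys. Rev. A {\bf 42}, 711 (1990).
\bibitem{threeloop} C. Husemann and K. J. Wiese, arXiv:1707.09802.
\bibitem{dehp} B. Dembin, D. Elboim, D. Hadas, and R. Peled, arXiv:2401.06768.
\bibitem{schulz} U. Schulz, J. Villain, E. Br\'ezin, and H. Orland, J. Stat. Phys. {\bf 51}, 1 (1988).
\bibitem{bk} A. Bovier and C. K\"ulske, J. Stat. Phys. {\bf 83}, 751 (1996).
\bibitem{bgp} M. Bassan, S. Gilboa, and R. Peled, arXiv:2309.06437.
\bibitem{dg} B. Dembin and C. Garban, arXiv:2301.11248.
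\bibitem{ggt} G. Gallo, M. D. Grigoriadis, and R. E. Tarjan, SIAM J. Comput. {\bf 18}, 30 (1989); A. Chambolle and J. Darbon, Int. J. Comput. Vis. {\bf 84}, 288 (2009).
\bibitem{mlw} A. A. Middleton, P. Le Doussal, and K. J. Wiese, Phys. Rev. Lett. {\bf 98}, 155701 (2007).
\bibitem{mw} M. Meyer and M. Woodroofe, Ann. Statist. {\bf 28}, 1083 (2000).
\bibitem{wa} J. Wehr and M. Aizenman, J. Stat. Phys. {\bf 60}, 287 (1990).
\bibitem{np} C. M. Newman and M. S. T. Piza, Ann. Probab. {\bf 23}, 977 (1995); C. Licea, C. M. Newman, and M. S. T. Piza, Probab. Theory Relat. Fields {\bf 106}, 559 (1996).
\bibitem{as} S. N. Armstrong and C. K. Smart, Arch. Ration. Mech. Anal. {\bf 214}, 867 (2014).
\bibitem{stein} C. M. Stein, Ann. Statist. {\bf 9}, 1135 (1981).
\end{thebibliography}
\end{document}
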